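\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathbf g}
\newcommand{\ab}{\underline\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the global initial boundary value problem for the Einstein vacuum equations with absorbing boundary conditions}
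\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Einstein vacuum equations in a ball, with the incoming null component of the Weyl tensor prescribed on the timelike boundary. We prove that Minkowski space is globally nonlinearly stable for this problem. Small initial and boundary data, with no symmetry and no decay in time, give a solution for all future times. When the incoming radiation stops, the solution converges exponentially to the flat metric, and two solutions with the same boundary data converge exponentially to each other. The result allows partial reflection with any coefficient less than one, and it also holds for balls of any radius in anti-de Sitter space or in the static patch of de Sitter space. The main difficulty is to control the gauge and the constraints for infinite time in a region where waves cannot disperse. We introduce a reduced system for which the boundary is non-characteristic, every gauge and constraint mode leaves the domain, and only the two polarisations of the field need boundary conditions. Its symmetriser is at the same time a Morawetz multiplier.
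\end{abstract}

\section{Introduction}

The Einstein vacuum equations (EVE) with cosmological constant $\Lambda$,
\begin{equation}\label{EVE}
\mathrm{Ric}(\g)=\Lambda\g,
\end{equation}
are usually studied through their Cauchy problem. The data are a Riemannian $3$-manifold $(\Sigma,h)$ and a symmetric $2$-tensor $k$ such that
\begin{equation}\label{constr}
R(h)-|k|^2+(\mathrm{tr}\,k)^2=2\Lambda,\qquad \mathrm{div}\,k-d\,\mathrm{tr}\,k=0.
\end{equation}
Such data have a unique maximal development \cite{CB,CBG}. For $\Lambda=0$ and small asymptotically flat data, Christodoulou and Klainerman \cite{CK} proved that this development is complete and disperses to Minkowski space.

We study the corresponding global question when $\Sigma$ is a compact ball, so that the spacetime has a timelike boundary $\cT$ at finite distance. There are two main reasons to do so.
\begin{itemize}
\item Numerical simulations are often run on a ball for many crossing times. A standard absorbing condition on the outer sphere prescribes the Weyl scalar $\Psi_0$, see \cite{BS,ST}. One would like to know that the truncated problem has a solution for all time, and that errors made at the boundary do not accumulate.
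\item In a bounded region there is no dispersion, and all decay must come from the boundary. Confined gravitational systems with reflecting walls are expected to be unstable \cite{BR}.
\end{itemize}

The local theory of the initial boundary value problem (IBVP) goes back to Friedrich \cite{F95} in the anti-de Sitter case and to Friedrich and Nagy \cite{FN} for boundaries at finite distance. It was developed in harmonic gauge by Kreiss, Reula, Sarbach and Winicour \cite{KRSW}, and in maximal gauge by Fournodavlos and Smulevici \cite{FS1}, who point to global problems as a possible application. More recent results concern totally geodesic and umbilic boundaries \cite{FS2,FS3}, Dirichlet-type data \cite{AA} and the conformal field equations \cite{SV}. All of these are local in time. Su \cite{Su} has obtained a global existence result for totally geodesic boundaries. For absorbing conditions, Buchman and Sarbach \cite{BS} analysed the linear Bianchi equations in a flat ball, and Holzegel, Luk, Smulevici and Warnick \cite{HLSW} proved decay for these equations on anti-de Sitter space, with dissipation at conformal infinity. To our knowledge, no global result has been available for the nonlinear equations with an absorbing boundary at finite distance.

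One obstacle is that the position of $\cT$ is itself an unknown. In \cite{FN} it is fixed by prescribing the mean curvature. A tube $r=1+u(t)$ of mean curvature $2$ in Minkowski space satisfies $u''=2u$ to first order, so the round cylinder is then unstable even without radiation. For a more severe instability of this kind, see \cite{LRSW}.

In this paper, we prove global existence and asymptotic stability for boundary conditions of Friedrich--Nagy type on the curvature, which include $\Psi_0=0$. The proof rests on two choices.
\begin{itemize}
\item The frame and the coordinates are transported along a vector field that leaves the domain through $\cT$. The gauge then needs no boundary condition, and it is damped by the expansion of the flow.
\item The Bianchi equations are reduced with an explicit Hermitian form. For this form only $\Psi_0$ enters the domain, all constraints leave it, and the energy identity has a coercive bulk term.
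\end{itemize}

To state the result, we scale the area radius of the ball to one. Let $B=\{x\in\R^3:r=|x|\le1\}$, and put
\[
\cM=[0,\infty)\times B,\qquad \cT=[0,\infty)\times\Sp,\qquad \Sigma_t=\{t\}\times B,\qquad S_t=\Sigma_t\cap\cT .
\]
Assume $\kappa:=\Lambda/3<1$. The model solution is
\begin{equation}\label{model}
\bar\g=-f\,dt^2+\bar h,\qquad \bar h=f^{-1}dr^2+r^2g_{\Sp},\qquad f=1-\kappa r^2 .
\end{equation}
Up to scaling, this covers all radii in Minkowski and anti-de Sitter space, and all radii inside the de Sitter horizon. The model has the orthonormal coframe $\bar\theta^0=\sqrt f\,dt$, $\bar\theta^i=(\bar h^{1/2})_{ij}dx^j$, with connection forms $\bar\omega^a{}_b$.

Let $Y=\partial_t+x^i\partial_i$. A metric $\g$ inducing $h$ on $\Sigma_0$ is in the \emph{outflow gauge} if it has an orthonormal coframe $\theta^a$, with connection forms $\omega^a{}_b$, such that
\begin{gather}
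\theta^a(Y)=\bar\theta^a(Y),\qquad \omega^a{}_b(Y)=\bar\omega^a{}_b(Y),\label{gauge}\\
\theta^0|_{T\Sigma_0}=0,\qquad \theta^i|_{T\Sigma_0}=(h^{1/2})_{ij}dx^j .\label{initframe}
\end{gather}
For $\Lambda=0$, \eqref{gauge} says that the dual frame $e_a$ is parallel along $Y$ and that $Y=e_0+x^ie_i$. In any spacetime, this gauge is obtained from the initial slice by solving ordinary differential equations, see Subsection \ref{ss:gauge}.

Let $N$ be the outward unit normal of $\cT$ and $\nu$ the future unit normal of $S_t$ in $\cT$. With $W$ the Weyl tensor, define on $TS_t$
\[
\alpha=W(\nu+N,\cdot,\nu+N,\cdot),\qquad \ab=W(\nu-N,\cdot,\nu-N,\cdot).
\]
These are the real forms of $\Psi_0$ and $\Psi_4$. A hat denotes the trace-free part with respect to $g_{\Sp}$. Our only boundary condition is
\begin{equation}\label{bc}
\hat\alpha=\cC\hat\ab+q\qquad\text{on }\cT .
\end{equation}
Here $\cC$ is a fixed smooth endomorphism of the bundle of symmetric trace-free $2$-tensors on $\Sp$, and the boundary datum $q(t)$ is a section of that bundle. We assume
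\[
\mu:=\max_{\Sp}\|\cC\|<1,
\]
where $\|\cdot\|$ is the operator norm. For $\cC=0$ and $q=0$, \eqref{bc} is equivalent to $\Psi_0=0$.

We measure tensors by their components, in the norms
\[
\|u(t)\|_m^2=\sum_{j\le m}\|\partial_t^ju(t)\|^2_{H^{m-j}(B)},\qquad
|u(t)|_m^2=\sum_{j\le m}\|\partial_t^ju(t)\|^2_{H^{m-j}(\Sp)},\qquad
[q]_m^2=\sup_t\int_t^{t+1}|q|_m^2\,d\tau .
\]

\begin{theorem}\label{main}
Let $\Lambda<3$, $\mu<1$, and let $s\ge3$ be an integer. There are $\eps_0,\gamma,C>0$ with the following property. Let $(h,k)$ be a smooth solution of \eqref{constr} on $B$, and let $q$ be smooth and compatible with $(h,k)$ in the sense of Subsection \ref{ss:bc}. Put $\eps=\|h-\bar h\|_{H^{s+2}}+\|k\|_{H^{s+1}}$ and assume $\eps+[q]_s\le\eps_0$.
\begin{itemize}
\item[(i)] There is a unique smooth solution $\g$ of \eqref{EVE} on all of $\cM$, in the outflow gauge, with $\Sigma_t$ spacelike and $\cT$ timelike, which induces $(h,k)$ on $\Sigma_0$ and satisfies \eqref{bc}.
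\item[(ii)] For all $t\ge0$,
\[
\|(\g-\bar\g)(t)\|_s^2+\|W(t)\|_s^2\le Ce^{-2\gamma t}\eps^2+C\int_0^te^{-2\gamma(t-\tau)}|q(\tau)|_s^2\,d\tau .
\]
\item[(iii)] If $\g'$ arises from a second such data set $(h',k',q')$, then
\begin{align*}
\|(\g-\g')(t)\|_{s-1}^2+\|(W-W')(t)\|_{s-1}^2\le{}&Ce^{-2\gamma t}\big(\|h-h'\|^2_{H^{s+1}}+\|k-k'\|^2_{H^s}\big)\\
&+C\int_0^te^{-2\gamma(t-\tau)}|(q-q')(\tau)|_{s-1}^2\,d\tau .
\end{align*}
\end{itemize}
For $\Lambda=0$ one can take $\gamma=(1-\mu)/8$.
\end{theorem}

\begin{remark}\label{rem:comp}
Compatibility does not restrict $(h,k)$. For any small data there is a compatible $q$ which vanishes for $t\ge1$ and has $[q]_s\lesssim\eps$, see Subsection \ref{ss:bc}. The corresponding solution converges exponentially to $\bar\g$. One can take $q\equiv0$ if the data are spherically symmetric near $\partial B$, as are the data of \cite{Cor,CD}.
\end{remark}

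\begin{remark}
The condition $\mu<1$ is sharp at the linear level. If $\cC$ is an isometry, then Lemma \ref{lem:K} and \eqref{flux}, with $\delta=0$, show that the linearised Bianchi equations conserve a coercive energy.
\end{remark}

Since $q$ need not decay, the theorem also applies inside spacetimes that are far from flat. Give the orthonormal frame bundle of a spacetime the Riemannian metric $\sum(\theta^a)^2+\sum(\omega^a{}_b)^2$. Let $c:[0,\infty)\to\mathcal N$ be a unit timelike geodesic, with a parallel frame such that $e_0=\dot c$. We say that $\mathcal N$ has \emph{bounded geometry along $c$} if, for some $r_0>0$, the closed $r_0$-balls about these frames are compact, and the frame components of $\nabla^jW$, $j\le s+1$, are bounded on their union. This holds, for instance, along the circular timelike orbits of Kerr.

\begin{theorem}\label{tube}
Let $(\mathcal N,\g_*)$ be Ricci flat, with bounded geometry along $c$. For every small $R>0$ there is an immersion $\Phi:\cM\to\mathcal N$, with $\Phi(t,0)=c(Rt)$, such that $R^{-2}\Phi^*\g_*$ is one of the solutions of Theorem \ref{main}, with $\eps+[q]_s\lesssim R^2$. In particular, it attracts exponentially all solutions of that theorem with the same boundary data.
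\end{theorem}

In the infinite past the initial data are forgotten, and two free functions on the boundary determine the spacetime.

\begin{corollary}\label{eternal}
Let $s\ge4$. For every smooth $q$ on $\R\times\Sp$ with $[q]_s$ small enough, there is a $C^{s-2}$ solution of \eqref{EVE}, \eqref{gauge}, \eqref{bc} on $\R\times B$. It is the only one whose coframe, connection and curvature stay close to those of $\bar\g$ in $\|\cdot\|_s$ for all $t$. If $q$ is periodic in $t$, so is the solution.
\end{corollary}

\begin{remark}
The outflow gauge, and with it the position of $\cT$, is determined by the parametrised initial slice. Thus we do not solve the geometric uniqueness problem of Friedrich \cite{F09} by means of local boundary data. Our smallness condition is scale invariant, so we also say nothing about the limit of large balls at fixed wavelength.
\end{remark}

The use of frame, connection and Weyl tensor as unknowns, with a transported frame, is due to Friedrich \cite{F96}. Our gauge is a variant of the Fock--Schwinger gauge for the Cartan connection; for a gauge built on outgoing geodesics in the Cauchy problem, see \cite{LOW}. Hermitian forms were used to reduce spinor equations by Geroch \cite{Ge}. The idea of choosing the reduction so that no constraint enters the domain comes from \cite{F95,FN}, where the constraints propagate tangentially to $\cT$. Multipliers of Morawetz type were applied to the Bianchi equations with dissipative conditions in \cite{HLSW}. What is new here is a gauge and a form for which these mechanisms work together for infinite time.

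We set up the reduced system in Section \ref{s:frame} and prove Theorem \ref{main} in Section \ref{s:global}. The proof uses the fact that solutions of the reduced system solve the EVE, which is shown independently in Section \ref{s:EVE}. Section \ref{s:app} contains the proofs of Theorem \ref{tube} and Corollary \ref{eternal}.

\section{Framework}\label{s:frame}

Frame indices $a,b,\dots$ run from $0$ to $3$ and are moved with $\eta=\mathrm{diag}(-1,1,1,1)$. Consider a coframe $\theta^a$ with dual frame $e_a$, an $\mathfrak{so}(1,3)$-valued $1$-form $\omega^a{}_b$, and functions $W_{abcd}$ with the algebraic symmetries of a Weyl tensor. No relation between them is assumed. Let $\g=\eta_{ab}\theta^a\theta^b$, and let $\nabla$ be the metric connection defined by $\omega$. Set
\begin{equation}\label{cartan}
A=\begin{pmatrix}\omega^a{}_b&\theta^a\\-\kappa\theta_b&0\end{pmatrix},\qquad
\cW=\begin{pmatrix}\frac12W^a{}_{bcd}\,\theta^c\wedge\theta^d&0\\0&0\end{pmatrix},\qquad
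\Xi=dA+A\wedge A-\cW .
\end{equation}
These forms take values in the isometry algebra $\mathfrak g$ of the model. The translation part of $\Xi$ is the torsion $T^a=d\theta^a+\omega^a{}_b\wedge\theta^b$. Its Lorentz part is
\begin{equation}\label{Delta}
R^a{}_b-\kappa\,\theta^a\wedge\theta_b-\tfrac12W^a{}_{bcd}\,\theta^c\wedge\theta^d,\qquad R=d\omega+\omega\wedge\omega .
\end{equation}
Hence $\Xi=0$ exactly when $\nabla$ is the Levi-Civita connection, $\g$ solves \eqref{EVE}, and $W$ is its Weyl tensor. Bars refer to the model, so that $d\bar A+\bar A\wedge\bar A=0$.

\subsection{The gauge}\label{ss:gauge}

Condition \eqref{gauge} reads $A(Y)=\bar A(Y)$. To impose it, let $(\mathcal N,\g_*)$ be a solution containing $(B,h,k)$ as a spacelike hypersurface. The form $A$ is defined on the orthonormal frame bundle of $\mathcal N$ and trivialises the tangent bundle of the latter. For $y\in B$, let $c_y$ be the curve of frames that starts at the frame \eqref{initframe} over $y$ and solves
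\begin{equation}\label{develop}
A(\dot c_y(t))=\bar A(Y)(t,e^ty),\qquad e^t|y|\le1 .
\end{equation}
Put $\hat\Phi(t,x)=c_{e^{-t}x}(t)$, and let $\Phi$ be its projection to $\mathcal N$. Then $(\hat\Phi^*A)(Y)=\bar A(Y)$. So $\Phi^*\g_*$ is in the outflow gauge wherever $\Phi$ is an immersion, in particular near $\Sigma_0$.

The forms $\vartheta^i=dx^i-x^idt$ annihilate $Y$ and satisfy $\mathcal L_Y\vartheta^i=\vartheta^i$. In the gauge \eqref{gauge} we can therefore write
\[
A=\bar A+\beta_i\vartheta^i,\qquad \beta_i\in\mathfrak g .
\]
By Cartan's formula, the equation $i_Y\Xi=0$ is equivalent to
\begin{equation}\label{red1}
(Y+1)\beta_i+[\bar A(Y),\beta_i]=\cW(Y,\partial_i).
\end{equation}
The right-hand side has entries $W^a{}_{bcd}\,\bar\theta^c(Y)\,\theta^d(\partial_i)$ and contains no derivatives of the unknowns.

\subsection{The Bianchi equations}

Let $V_l\subset(\C^2)^{\otimes l}$ be the space of symmetric tensors, with the standard Hermitian product. As a real representation of $SL(2,\C)$, the space of Weyl tensors is $V_4$. We write $\psi\in V_4\subset\C^2\otimes V_3$ for the spinor corresponding to $W$. Let $\Pi$ and $\Pi^\perp$ be the orthogonal projections of $\C^2\otimes V_3$ onto $V_4$ and $V_4^\perp\cong V_2$. Both commute with $SL(2,\C)$.

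Let $\sigma_i$ be the Pauli matrices, acting on the first factor of $\C^2\otimes V_3$. Put $\sigma^a=(1,\sigma_i)$ and $\tilde\sigma^a=(1,-\sigma_i)$, so that $\tilde\sigma^a\sigma^b+\tilde\sigma^b\sigma^a=-2\eta^{ab}$. We fix the chirality so that the Weyl operator is $\sigma^a\nabla_a$, and define
\[
P=\sigma^a\nabla_a\psi\in\C^2\otimes V_3,\qquad \nabla_a\psi=e_a(\psi)+\rho(\omega(e_a))\psi,
\]
where $\rho$ is the representation of $\mathfrak{so}(1,3)$. We use the standard dictionary between tensors and spinors \cite{PR}. It is algebraic, and so it holds for any metric connection.
\begin{itemize}
\item[(a)] The tensor $\nabla_{[e}W_{|ab|cd]}$ is a real-linear function of $P$, which vanishes exactly when $P=0$. Its six components $\nabla_{[1}W_{|ab|23]}$, the Bianchi constraints, vanish exactly when $\Pi^\perp P=0$.
\end{itemize}
Given a unit vector $n\in\R^3$, let $o_\pm$ be unit eigenvectors of $n\cdot\sigma$ with eigenvalues $\pm1$. Let $v_j\in V_3$ and $u_l\in V_4$ be the sums of all tensor monomials in $o_\pm$ with exactly $j$, respectively $l$, factors $o_+$. With $v_{-1}=v_4=0$,
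\begin{equation}\label{basis}
|v_j|^2=\tbinom3j,\qquad |u_l|^2=\tbinom4l,\qquad u_l=o_-\otimes v_l+o_+\otimes v_{l-1}.
\end{equation}
Write $\psi=\sum\psi_lu_l$. Up to conventions, the $\psi_l$ are the Newman--Penrose scalars.
\begin{itemize}
\item[(b)] On $\{e_0,n^ie_i\}^\perp$, the tensor $W(e_0+n^ie_i,\cdot,e_0+n^ie_i,\cdot)$ depends only on $\psi_0u_0$, and $W(e_0-n^ie_i,\cdot,e_0-n^ie_i,\cdot)$ only on $\psi_4u_4$. Both maps are the same constant multiple of a real-linear isometry onto the symmetric trace-free tensors.
\end{itemize}

We now define the Hermitian form. Let $J_i$ be the operator on $V_3$ given by the sum of $\sigma_i$ over the three factors. Put
\[
\delta=\frac{1-\mu}4,\qquad y=\sqrt{\frac{f(1)}{f(r)}}\,x,\qquad z=|y|\in[0,1],\qquad Z=y^iJ_i,
\]
and
\begin{equation}\label{H}
H(x)=f^{3/2}\Big(1+\frac{Z^2-9|y|^2}{12}\Big)(1-\delta Z).
\end{equation}
This is a smooth, rotation equivariant family of Hermitian operators on $V_3$. We let it act on the second factor of $\C^2\otimes V_3$. At $x=rn$ we have $Zv_j=(2j-3)zv_j$. So $H$ is diagonal in the basis $v_j$, and $p_j:=\la v_j,Hv_j\ra=f^{3/2}w_j(z)$, where
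\begin{equation}\label{w}
w_0=1+3\delta z,\quad w_1=(3-2z^2)(1+\delta z),\quad w_2=(3-2z^2)(1-\delta z),\quad w_3=1-3\delta z .
\end{equation}
In particular $H>0$. We set $p_j=w_j=0$ for $j=-1,4$.

The reduced Bianchi equation is
\begin{equation}\label{red2}
\Pi HP=0 .
\end{equation}
Its principal part is $e_a^\mu\,\Pi(\sigma^a\otimes H)\Pi\,\partial_\mu$. The coefficients are Hermitian, and that of $\partial_t$ is positive when $\beta$ is small. Hence \eqref{red1}, \eqref{red2} form a quasilinear symmetric hyperbolic system for $U=(\beta,\psi)$, which we call the \emph{reduced system}. The model is the solution $U=0$.

For a $V_4$-valued function $\chi$, define
\[
Q^a[\chi]=\la\chi,(\sigma^a\otimes H)\chi\ra,\qquad \bar\cD\chi=\sigma^a\bar\nabla_a\chi .
\]

\begin{lemma}\label{lem:K}
We have $\partial_\mu(\bar e_a^\mu Q^a[\chi])=2\,\mathrm{Re}\la\chi,H\bar\cD\chi\ra-K[\chi]$, where, for $x\neq0$,
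\[
K[\chi]=\delta\sqrt{ff(1)}\,\Big(3|\chi_0|^2+(12-2z^2)|\chi_1|^2+(18-4z^2)|\chi_2|^2+(12-2z^2)|\chi_3|^2+3|\chi_4|^2\Big).
\]
In particular $K[\chi]\ge\frac73\delta\sqrt{ff(1)}\,|\chi|^2$ on $B$.
\end{lemma}

\begin{proof}
Since $\det\bar\g=-1$, the left-hand side is the $\bar\g$-divergence of $Q$. The identity therefore holds with $K[\chi]=-\la\chi,(\sigma^a\otimes\bar\nabla_aH)\chi\ra$, where $H$ is differentiated as a Hermitian form on $V_3$. Fix $x=rn$ and choose the axes so that $n=(0,0,1)$. The form $K$ is invariant under rotations about $n$, so it is diagonal in the basis $u_l$.

The model frame is parallel along radial lines. The form $\bar\omega(\bar e_0)$ is a boost, which acts on $\C^2$ as $\frac12(\sqrt f)'\sigma_3$. Along the coordinate spheres, the radial unit vector turns at the rate $\sqrt f/r$. As $H$ is equivariant, this gives
\[
\bar\nabla_3H=\sqrt f\,\partial_rH,\quad \bar\nabla_0H=-(\sqrt f)'J_3H,\quad
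\bar\nabla_1H=-\frac{i\sqrt f}{2r}[J_2,H],\quad \bar\nabla_2H=\frac{i\sqrt f}{2r}[J_1,H].
\]
With $\sigma_\pm=\frac12(\sigma_1\pm i\sigma_2)$ and $J_\pm=\frac12(J_1\pm iJ_2)$,
\[
\sigma_1\otimes\bar\nabla_1H+\sigma_2\otimes\bar\nabla_2H=\frac{\sqrt f}r\big(\sigma_+\otimes[J_-,H]+\text{adjoint}\big).
\]
From \eqref{basis}, $J_-v_l=(4-l)v_{l-1}$ and $(4-l)\binom3{l-1}=l\binom3l$, we get
\[
\la u_l,(\sigma_+\otimes[J_-,H])u_l\ra=lp_l-(4-l)p_{l-1}.
\]
Consequently,
\[
K[u_l]=\sqrt f\,(p_l'-p_{l-1}')-\frac{2\sqrt f}r\big(lp_l-(4-l)p_{l-1}\big)+(\sqrt f)'\big((2l-3)p_l+(2l-5)p_{l-1}\big).
\]
Insert $p_j=f^{3/2}w_j(z)$, and use $z'=\sqrt{f(1)}f^{-3/2}$ and $\sqrt f/r-(\sqrt f)'=\sqrt f\,z'/z$. The result is
\[
K[u_l]=\sqrt{ff(1)}\,\Big(\partial_zw_l-\partial_zw_{l-1}-\frac2z\big(lw_l-(4-l)w_{l-1}\big)\Big).
\]
For the weights \eqref{w}, the terms without $\delta$ cancel, and for $l=0,\dots,4$ the bracket equals $\delta$ times $3$, $12-2z^2$, $18-4z^2$, $12-2z^2$, $3$. The lower bound follows from $|\chi|^2=\sum\binom4l|\chi_l|^2$, and it extends to $x=0$ by continuity.
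\end{proof}

\subsection{Boundary data and boundary conditions}\label{ss:bc}

\emph{Boundary conditions.} The vectors $\nu$ and $N$ are pointwise functions of $\theta$. So \eqref{bc} has the form
\begin{equation}\label{bc2}
\cB(x,\beta)\psi=q,
\end{equation}
where $\cB$ is smooth and real-linear in $\psi$. By (b), the map $\cB_0=\cB(x,0)$ has rank two, and $|\chi_0|\le\mu|\chi_4|$ on its kernel.

At $r=1$ the weights \eqref{w} are $1+3\delta$, $1+\delta$, $1-\delta$, $1-3\delta$. By \eqref{basis}, the outward flux of the model is
\begin{equation}\label{flux}
\begin{split}
x_i\bar e_a^iQ^a[\chi]&=f(1)^2\sum_{j=0}^3w_j(1)\big(|\chi_{j+1}|^2-|\chi_j|^2\big)\\
&=f(1)^2\Big(-(1+3\delta)|\chi_0|^2+2\delta\big(|\chi_1|^2+|\chi_2|^2+|\chi_3|^2\big)+(1-3\delta)|\chi_4|^2\Big).
\end{split}
\end{equation}
This form is non-degenerate, with two negative real directions. Since $3\delta<1-\mu$, we have $\mu^2(1+3\delta)\le\mu^2(2-\mu)\le\mu<1-3\delta$. So the form is positive definite on $\ker\cB_0$. These properties are stable under perturbation. For small $\beta$, and some $c,C>0$, we obtain
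\begin{equation}\label{flux2}
x_ie_a^iQ^a[\chi]\ge c|\chi|^2-C|\cB_0\chi|^2\qquad\text{on }\cT .
\end{equation}
The boundary matrix of \eqref{red1} is the identity.

\emph{Initial data.} We define the pull-back of $A$ to $\Sigma_0$ as follows. The coframe is \eqref{initframe}, the $\omega^i{}_j$ are the connection forms of $h$, and $\omega^i{}_0=\omega^0{}_i=-k(\cdot,e_i)$. This determines $\beta(0)$, and the torsion pulls back to zero.

By the Gauss and Codazzi equations, \eqref{constr} is exactly the trace condition under which the pull-back of $R^a{}_b-\kappa\theta^a\wedge\theta_b$ has components $W^a{}_{bij}$ for some Weyl tensor $W$. This tensor is unique, and we take it as $\psi(0)$. Thus
\begin{equation}\label{Xi0}
\Xi|_{T\Sigma_0}=0 .
\end{equation}
The reduced system determines all time derivatives of $U$ at $t=0$. For one or two small data sets, the Sobolev product rules give
\begin{equation}\label{init}
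\|U(0)\|_s\lesssim\eps,\qquad \|(U-U')(0)\|_{s-1}\lesssim\|h-h'\|_{H^{s+1}}+\|k-k'\|_{H^s}.
\end{equation}

\emph{Compatibility conditions.} We call $q$ \emph{compatible} with $(h,k)$ if \eqref{bc2} holds to all orders in $t$ on $S_0$. This only prescribes the Taylor series of $q$ at $t=0$.

By \eqref{init} and the trace theorem, the coefficient of order $j\le s-1$ is $O(\eps)$ in $H^{s-j-1/2}(\Sp)$. These coefficients therefore have a smooth extension, supported in $t\le1$, of size $O(\eps)$ in $H^s(\cT)$. Borel's construction adds the remaining ones with an arbitrarily small change of this norm. If the data are spherically symmetric near $\partial B$, then so is the formal solution there, and the series of $\hat\alpha$ and $\hat\ab$ vanish. This justifies Remark \ref{rem:comp}.

\emph{Local existence.} We use the following standard theorem, see \cite{RM,Sch,Gu} and \cite[Chapter 11]{BGS}.
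\begin{quote}
Consider a quasilinear symmetric hyperbolic system on $[0,\infty)\times B$, with smooth coefficients defined for $U$ in an open set $\cO$. Impose a linear boundary condition $\cB_0U=q$, with $\cB_0$ smooth and onto. Assume that, for all states in $\cO$, the outward boundary matrix is invertible, has $\mathrm{rank}\,\cB_0$ negative eigenvalues, and is positive definite on $\ker\cB_0$. Then smooth data, with values in $\cO$ and compatible to all orders, have a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $U$ leaves every compact subset of $\cO$ or is unbounded in $C^1$.
\end{quote}
To make \eqref{bc2} linear, let $\cB_0^{-1}$ be a smooth right inverse of $\cB_0$. Put $\Theta=1+\cB_0^{-1}(\cB(x,\beta)-\cB_0)$ on $\Sp$, and extend it smoothly to $B$ with $\Theta(x,0)=1$. In the unknown $(\beta,\Theta\psi)$ the boundary condition is linear, since $\cB=\cB_0\Theta$.

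After this change of unknown, multiply the system by the transposed Jacobian of the inverse change. It is then again symmetric hyperbolic. The Jacobian is the identity at $U=0$, so by \eqref{flux} the hypotheses of the theorem hold in a small neighbourhood $\cO$ of $0$. We take $\cO$ so small that, in addition, $\theta$ is a coframe, $\Sigma_t$ is spacelike, $\cT$ is timelike, and \eqref{flux2} and Proposition \ref{prop:EVE} apply.

\subsection{The commuted equations}\label{ss:comm}

We treat one solution and the difference of two solutions together. Let $U,U'$ solve the reduced system on $[0,T]\times B$, with boundary data $q,q'$ and with $\Xi=0$, $P=0$. Assume that, for a small $\eps_1>0$,
\begin{equation}\label{boot}
\|U(t)\|_s,\ \|U'(t)\|_s\le\eps_1,\qquad\text{and either } m=s-1,\ \text{ or }\ m=s\text{ and }U'=0 .
\end{equation}
A tilde denotes the difference, as in $\wt U=U-U'$. Implicit constants do not depend on $T$ or $\eps_1$.

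Let $\Gamma$ denote $\partial_t$ or one of the three infinitesimal rotations, acting on both $x$ and the components. Let $\Gamma^I$ denote a product of $|I|$ such operators. They are tangent to $\cT$, and they commute with $\bar\cD$ and with $Y$. Put $\cD=\bar\cD+\sigma^a(e_a-\bar e_a)$, where $e_a$ is the frame of $U$.

\begin{lemma}\label{lem:comm}
At each time,
\begin{gather}
\sum_{|I|\le m}\|\cD\Gamma^I\wt\psi\|_{L^2}+\|\bar\cD\wt\psi\|_{m-1}\lesssim\eps_1\|\wt U\|_m,\label{c1}\\
\big\|(Y+1)\wt\beta+[\bar A(Y),\wt\beta]\big\|_m\lesssim\|\wt\psi\|_m+\eps_1\|\wt U\|_m,\label{c2}\\
|\cB_0\wt\psi|_m\lesssim|\wt q|_m+\eps_1|\wt U|_m .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
Since $m\ge2$, both $\|\cdot\|_m$ and $|\cdot|_m$ are algebra norms, and the usual composition estimates hold. This gives \eqref{c2} at once.

The equation $P=0$ reads $\cD\psi=M(x,\beta)\psi$, with $M$ smooth and $M(x,0)=0$. Hence
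\[
\cD\wt\psi=M(x,\beta)\psi-M(x,\beta')\psi'-\sigma^a(e_a-e_a')\psi' .
\]
The right-hand side is $O(\eps_1\|\wt U\|_m)$ in $\|\cdot\|_m$. Indeed, either $\psi'=0$ or $\|\psi'\|_{m+1}\le\eps_1$.

The commutator $[\cD,\Gamma^I]\wt\psi$, and the derivatives of order at most $m-1$ of $(\cD-\bar\cD)\wt\psi$, are sums of terms $\partial^{j}(e-\bar e)\,\partial^{l}\wt\psi$ with bounded coefficients, where $j,l\le m$ and $j+l\le m+1$. The factors lie in $H^{s-j}(B)$ and $H^{m-l}(B)$. These exponents are non-negative and their sum is at least $s-1\ge2$. So the product is $O(\eps_1\|\wt\psi\|_m)$ in $L^2$, and \eqref{c1} follows.

For \eqref{c3}, write $\cB_0\psi=q-(\cB(x,\beta)-\cB_0)\psi$. The trace theorem gives $|U|_{s-1},|U'|_{s-1}\lesssim\eps_1$, which settles the case $m=s-1$. For $m=s$ we use
\[
|(\cB(x,\beta)-\cB_0)\psi|_s\lesssim|U|_{s-1}|U|_s .
\]
To see this, expand by the chain rule. If one factor carries all $s$ derivatives, the others are in $L^\infty(\Sp)$. Otherwise the factor of highest order is bounded in $H^1(\Sp)$ by $|U|_s$, the others are bounded in $H^1(\Sp)$ by $|U|_{s-1}$, and $H^1(\Sp)\subset L^p$ for all $p<\infty$.
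\end{proof}

\section{Global existence}\label{s:global}

By Lemma \ref{lem:K}, there is $\gamma_1>0$ such that
\begin{equation}\label{gamma1}
K[\chi]\ge2\gamma_1\,\bar e_a^0Q^a[\chi].
\end{equation}
With $\kappa_+=\max(\kappa,0)$, we fix
\[
0<\gamma<\min(\gamma_1,\,1-\sqrt{\kappa_+}).
\]
For $\Lambda=0$ we have $H\le\frac74$. So we can take $\gamma_1=\frac23\delta=(1-\mu)/6$ and $\gamma=(1-\mu)/8$.

We first show that the full Bianchi operator recovers all derivatives from the tangential ones.

\begin{lemma}\label{lem:ell}
For $m\ge1$, $\ \|\chi\|_m\lesssim\sum_{|I|\le m}\|\Gamma^I\chi\|_{L^2}+\|\bar\cD\chi\|_{m-1}$.
\end{lemma}

\begin{proof}
In $\{r\ge\frac14\}$, the operators $\Gamma$ span all directions tangent to the cylinders of constant $r$. The coefficient of $\partial_r$ in $\bar\cD$ is $\sqrt f\,n\cdot\sigma$, which is invertible. The estimate in this region follows by induction on the number of radial derivatives.

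The spatial part of $\bar\cD$ is elliptic. Take radii $\frac12=r_0<\dots<r_m<1$. For $j<m$, interior elliptic estimates give
\[
\|\partial_t^j\chi\|_{H^{m-j}(r<r_j)}\lesssim\|\partial_t^{j+1}\chi\|_{H^{m-j-1}(r<r_{j+1})}+\|\partial_t^j\chi\|_{L^2}+\|\bar\cD\chi\|_{m-1}.
\]
Downward induction on $j$ gives the estimate in $\{r\le\frac12\}$.
\end{proof}

The next lemma expresses the damping of the gauge.

\begin{lemma}\label{lem:tr}
Let $m\ge2$ and $0\le\gamma'<1-\sqrt{\kappa_+}$. If $u$ is $\mathfrak g$-valued and $(Y+1)u+[\bar A(Y),u]=G$, then, uniformly in $t$,
\[
\sup_{\tau\le t}e^{\gamma'\tau}\|u(\tau)\|_m\lesssim\|u(0)\|_m+\sup_{\tau\le t}e^{\gamma'\tau}\|G(\tau)\|_m .
\]
\end{lemma}

\begin{proof}
The connection $\bar A$ is flat and independent of $t$. Hence $\bar A=\mathsf F^{-1}d\mathsf F$ with $\mathsf F(t,x)=e^{t\xi}\mathsf F_0(x)$, where $\xi=\bar A(\partial_t)|_{x=0}$. Write $u^\sharp=\mathsf F_0u\mathsf F_0^{-1}$. The equation becomes $(Y+1+\mathrm{ad}\,\xi)u^\sharp=G^\sharp$, and so
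\[
u^\sharp(t,x)=e^{-t(1+\mathrm{ad}\,\xi)}u^\sharp(0,e^{-t}x)+\int_0^te^{-(t-\tau)(1+\mathrm{ad}\,\xi)}G^\sharp(\tau,e^{\tau-t}x)\,d\tau .
\]
The element $\xi$ is the unit time translation. By \eqref{cartan}, $\mathrm{ad}\,\xi$ annihilates $\xi$ and the spatial rotations. It maps a pair $(v^i,\lambda^i{}_0)$ of a spatial translation and a boost to $(-\lambda^i{}_0,-\kappa v^i)$. Therefore
\[
\|e^{-t\,\mathrm{ad}\,\xi}\|\lesssim(1+t)e^{t\sqrt{\kappa_+}}\qquad\text{on }\mathfrak g .
\]

The dilations $w\mapsto w(\lambda\,\cdot)$, $0<\lambda\le1$, are uniformly bounded on $H^m(B)$. For derivatives of order $j\ge2$, scaling gives a factor $\lambda^{j-3/2}$. For $j=1$, use $H^1\subset L^6$, which gives a factor $\lambda^{1/2}$. For $j=0$, use $H^2\subset L^\infty$.

This proves the estimate for $\|u(\tau)\|_{H^m}$. Finally, the equation gives $\|u\|_m\lesssim\|u\|_{H^m}+\|G\|_{m-1}$.
\end{proof}

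We can now prove the main estimate.

\begin{proposition}\label{prop:est}
If $\eps_1$ is small enough, then in the setting of Subsection \ref{ss:comm}, for $0\le t\le T$,
\[
\|\wt U(t)\|_m^2\lesssim e^{-2\gamma t}\|\wt U(0)\|_m^2+\int_0^te^{-2\gamma(t-\tau)}|\wt q(\tau)|_m^2\,d\tau .
\]
\end{proposition}

\begin{proof}
Replacing $\bar e_a$ by $e_a$ in Lemma \ref{lem:K} gives
\[
\partial_\mu(e_a^\mu Q^a[\chi])=2\,\mathrm{Re}\la\chi,H\cD\chi\ra-K[\chi]+O\big(|\beta|+|\partial\beta|\big)|\chi|^2 .
\]
Here $|\beta|+|\partial\beta|\lesssim\eps_1$, because $s\ge3$. Take $\chi=\Gamma^I\wt\psi$ with $|I|\le m$, put $\cE_I=\int_Be_a^0Q^a[\chi]\,dx$, and integrate over $B$. By \eqref{flux2}, \eqref{c1} and \eqref{gamma1},
\begin{equation}\label{EI}
\cE_I'+2\gamma_1\cE_I+c\|\Gamma^I\wt\psi\|^2_{L^2(\Sp)}\lesssim\eps_1\|\wt U\|_m^2+\|\cB_0\Gamma^I\wt\psi\|^2_{L^2(\Sp)} .
\end{equation}
The commutator $[\cB_0,\Gamma^I]$ is a tangential operator of order $|I|-1$. So \eqref{c3} gives
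\[
\|\cB_0\Gamma^I\wt\psi\|_{L^2(\Sp)}\lesssim|\wt q|_m+\eps_1|\wt U|_m+\sum_{|I'|<|I|}\|\Gamma^{I'}\wt\psi\|_{L^2(\Sp)} .
\]
Multiply \eqref{EI} by $\lambda^{|I|}$ and sum over $I$. If $\lambda>0$ is small, independently of $\eps_1$, the lower order boundary terms are absorbed. For $\cE_\psi=\sum\lambda^{|I|}\cE_I$ we obtain, with a new $c>0$,
\begin{equation}\label{Epsi}
\cE_\psi'+2\gamma_1\cE_\psi+c|\wt\psi|_m^2\lesssim\eps_1\|\wt U\|_m^2+|\wt q|_m^2+\eps_1^2|\wt U|_m^2 .
\end{equation}

The last term contains the trace of $\wt\beta$ at top order, which we control by the outflow. Let $\cE_\beta=\sum_{|I|\le m}\|\Gamma^I\wt\beta\|_{L^2}^2$. By \eqref{c2}, $\|Y\Gamma^I\wt\beta\|_{L^2}\lesssim\|\wt U\|_m$. Integration by parts then gives
\[
\cE_\beta'+2\gamma_1\cE_\beta+c|\wt\beta|_m^2\lesssim\|\wt U\|_m^2 .
\]
Add $\eps_1$ times this inequality to \eqref{Epsi}. For small $\eps_1$ the term $\eps_1^2|\wt U|_m^2$ is absorbed, and $\cE=\cE_\psi+\eps_1\cE_\beta$ satisfies
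\begin{equation}\label{E}
\cE'+2\gamma_1\cE\lesssim\eps_1\|\wt U\|_m^2+|\wt q|_m^2 .
\end{equation}

Define the non-decreasing functions
\[
X(t)=\sup_{\tau\le t}e^{\gamma\tau}\|\wt U(\tau)\|_m,\qquad D(t)^2=\|\wt U(0)\|_m^2+\int_0^te^{2\gamma\tau}|\wt q|_m^2\,d\tau .
\]
Since $\gamma<\gamma_1$, integrating \eqref{E} yields $e^{2\gamma t}\cE(t)\lesssim D(t)^2+\eps_1X(t)^2$. Lemma \ref{lem:ell} and \eqref{c1} now give
\[
\sup_{\tau\le t}e^{\gamma\tau}\|\wt\psi(\tau)\|_m\lesssim D(t)+\sqrt{\eps_1}\,X(t).
\]
By Lemma \ref{lem:tr} and \eqref{c2}, the same bound holds for $\wt\beta$. Thus $X\lesssim D+\sqrt{\eps_1}X$. For small $\eps_1$ we conclude that $X\lesssim D$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eps_1$ as in Proposition \ref{prop:est}, and so small that $\|U\|_s\le\eps_1$ confines $U$ to a compact subset of $\cO$. Let $U$ be the maximal solution of the reduced system with the data of Subsection \ref{ss:bc}, defined on $[0,T_*)$. By Proposition \ref{prop:EVE} below, it satisfies $\Xi=0$ and $P=0$.

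On any interval $[0,T]$ where $\|U\|_s\le\eps_1$, Proposition \ref{prop:est} with $U'=0$ and \eqref{init} give
\begin{equation}\label{final}
\|U(t)\|_s^2\lesssim e^{-2\gamma t}\eps^2+\int_0^te^{-2\gamma(t-\tau)}|q|_s^2\,d\tau\lesssim\eps_0^2 .
\end{equation}
For small $\eps_0$ this improves the assumed bound, so by continuity \eqref{final} holds on $[0,T_*)$. As $s\ge3$, $U$ is bounded in $C^1$, and hence $T_*=\infty$.

Since $\Xi=0$, the metric $\g=\eta_{ab}\theta^a\theta^b$ solves \eqref{EVE} and has Weyl tensor $W$. By construction it is in the outflow gauge, induces $(h,k)$, and satisfies \eqref{bc}. Estimate (ii) follows from \eqref{final}. Estimate (iii) follows from \eqref{init} and Proposition \ref{prop:est} with $m=s-1$.

Any other solution as in (i) has $\Xi=0$ and $P=0$. It therefore gives a solution of the reduced system with the same data. The set of $T$ such that the two solutions agree on $[0,T]$ is closed, and it is open by local uniqueness. This proves uniqueness.
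\end{proof}

\section{Vanishing of the constraints: Solution to the EVE}\label{s:EVE}

The following statement uses neither the boundary condition nor the estimates of Section \ref{s:global}.

\begin{proposition}\label{prop:EVE}
Let $U$ be a smooth solution of \eqref{red1}, \eqref{red2} on $[0,T]\times B$, with values in a sufficiently small neighbourhood of $0$. If \eqref{Xi0} holds, then $\Xi=0$ and $P=0$ on $[0,T]\times B$.
\end{proposition}

By \eqref{red2}, $\zeta:=HP$ takes values in $V_4^\perp$. We derive a linear homogeneous system for $(\Xi,\zeta)$ and show that all its modes leave the domain. Below, $L(\Xi,\zeta)$ denotes any real-linear algebraic expression in $\Xi$ and $\zeta$ whose coefficients are smooth on $[0,T]\times B$.

\subsection{The propagation equations}

Let $d_A$ be the exterior covariant derivative of $A$. The identity $d_A(dA+A\wedge A)=0$ gives
\begin{equation}\label{dXi}
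d_A\Xi=-d_A\cW .
\end{equation}
The translation part of $d_A\cW$ vanishes, since $W^a{}_{[bcd]}=0$. Its Lorentz part is
\begin{equation}\label{dW}
\tfrac12\nabla_eW^a{}_{bcd}\,\theta^e\wedge\theta^c\wedge\theta^d+W^a{}_{bcd}\,T^c\wedge\theta^d .
\end{equation}
By (a), it follows that $d\Xi=L(\Xi,\zeta)$. Since $i_Y\Xi=0$, we have $\mathcal L_Y\Xi=i_Yd\Xi$. In coordinates,
\begin{equation}\label{prop1}
Y(\Xi_{\mu\nu})=L(\Xi,\zeta).
\end{equation}

Next, the Lorentz invariance of $\sigma^a$ gives $e_b(P)=\sigma^a\nabla_b\nabla_a\psi+L(\Xi,\zeta)$. Moreover,
\[
\tilde\sigma^b\sigma^a\nabla_b\nabla_a\psi=-\nabla^a\nabla_a\psi+\tfrac12\tilde\sigma^b\sigma^a\big(\rho(R(e_b,e_a))\psi-T^c(e_b,e_a)\nabla_c\psi\big).
\]
Apply $\Pi^\perp$. The first term on the right lies in $V_4$ and disappears. The torsion term has the form $L(\Xi,\zeta)$. By \eqref{Delta}, $R$ is the sum of the Lorentz part of $\Xi$, the term $\kappa\,\theta\wedge\theta$, and the term containing $W$. The first of these again contributes $L(\Xi,\zeta)$.

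The other two contribute $SL(2,\C)$-equivariant maps from $V_4$ to $V_4^\perp\cong V_2$, one linear and one real-quadratic. Both vanish, because $V_2$ does not occur in
\[
V_4,\qquad \mathrm{Sym}^2V_4=V_8\oplus V_4\oplus V_0,\qquad \overline{V_4}\otimes V_4 .
\]
Hence $\Pi^\perp\tilde\sigma^be_b(P)=L(\Xi,\zeta)$. Substituting $P=H^{-1}\zeta$, we find
\begin{equation}\label{prop2}
e_b^\mu\,\Pi^\perp(\tilde\sigma^b\otimes H^{-1})\Pi^\perp\,\partial_\mu\zeta=L(\Xi,\zeta).
\end{equation}
For small $\beta$, the system \eqref{prop1}, \eqref{prop2} is symmetric hyperbolic.

\subsection{Initial and boundary terms}

On $\Sigma_0$ we have $\Xi=0$, by \eqref{Xi0} and $i_Y\Xi=0$. Pull \eqref{dXi} back to $\Sigma_0$. The left-hand side vanishes, and so the pull-back of \eqref{dW} vanishes too. On $\Sigma_0$ the torsion is zero and $\theta^0$ pulls back to zero. Hence $\nabla_{[1}W_{|ab|23]}=0$ there, and (a) gives $P\in V_4$. Then
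\[
\la P,HP\ra=\la P,\Pi HP\ra=0,
\]
so that $\zeta=0$ on $\Sigma_0$.

The outward boundary matrix of \eqref{prop1} is the identity. For $\beta=0$, that of \eqref{prop2} is $-\sqrt{f(1)}\,\Pi^\perp(n\cdot\sigma\otimes H^{-1})\Pi^\perp$. By \eqref{basis}, the space $V_4^\perp$ has the basis
\[
\tbinom3l^{-1}o_-\otimes v_l-\tbinom3{l-1}^{-1}o_+\otimes v_{l-1},\qquad l=1,2,3 .
\]
In this basis the boundary form is diagonal, with entries
\[
\sqrt{f(1)}\,\Big(\frac1{p_l(1)}-\frac1{p_{l-1}(1)}\Big).
\]
These are positive, because $w_0(1)>w_1(1)>w_2(1)>w_3(1)>0$. The form remains positive definite for small $\beta$.

\subsection{Energy estimate}

\begin{proof}[Proof of Proposition \ref{prop:EVE}]
Multiply \eqref{prop1} by $\Xi_{\mu\nu}$ and \eqref{prop2} by $\zeta$, take real parts, and integrate over $B$. The flux through $\Sp$ is non-negative. The resulting energy $\mathcal F(t)$ is equivalent to $\|\Xi(t)\|_{L^2}^2+\|\zeta(t)\|_{L^2}^2$, and it satisfies $\mathcal F'\le C_U\mathcal F$ and $\mathcal F(0)=0$. By Gronwall's inequality, $\mathcal F=0$.
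\end{proof}

\section{World tubes and eternal solutions}\label{s:app}

\begin{proof}[Proof of Theorem \ref{tube}]
Work with the metric $R^{-2}\g_*$, in normal coordinates at $c(0)$ adapted to the given frame. Let $\Sigma_0$ be the unit ball in the coordinate hyperplane orthogonal to $\dot c(0)$. On a fixed coordinate neighbourhood of $\Sigma_0$, the metric is $\eta+O(R^2)$ in every $C^l$ norm. In particular $\eps\lesssim R^2$.

Define $\hat\Phi$ by \eqref{develop}. Then $\hat\Phi(t,0)$ is the parallel frame at $c(Rt)$. Let $U=(\beta,\psi)$ be given by the pull-backs of $A$ and $W$ under $\hat\Phi$. Equation \eqref{red1} holds wherever $\hat\Phi$ is defined, whether or not $\Phi$ is an immersion. Also, $\|U(0)\|_{s+1}\lesssim R^2$.

Suppose that $\hat\Phi$ is defined on $[0,T]\times B$, and that $\|\beta\|_{s+1}\le\eps_2$ there, for a small constant $\eps_2$. Following the segment from $(t,0)$ to $(t,x)$, we see that $\hat\Phi(t,x)$ lies within distance $O(R+\eps_2)<r_0/2$ of $\hat\Phi(t,0)$, in the frame bundle of $\g_*$. Hence the frame components of $\nabla^j\psi$, $j\le s+1$, for the rescaled metric are $O(R^2)$.

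The identities $d(\nabla^j\psi)=\theta^a\nabla_a\nabla^j\psi-\rho(\omega)\nabla^j\psi$ then give $\|\psi\|_{s+1}\lesssim R^2$. Lemma \ref{lem:tr}, with $\gamma'=0$, gives $\|\beta\|_{s+1}\lesssim R^2$, uniformly in $T$. For small $R$ this improves the assumption.

On bounded time intervals the curves \eqref{develop} stay in a compact set, so they can be continued. Thus $\hat\Phi$ is defined on $\cM$, and $\|U\|_{s+1}\lesssim R^2$ for all time. In particular $\theta$ is a coframe and $\Phi$ is an immersion. The datum $q=\cB(x,\beta)\psi$ is smooth and compatible, and $[q]_s\lesssim R^2$ by the trace theorem. The claims now follow from parts (i) and (iii) of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eternal}]
Let $\phi$ be smooth, with $\phi(t)=0$ for $t\le1$ and $\phi(t)=1$ for $t\ge2$. Let $U_j$ be the solution with the model data at time $-j$ and boundary data $\phi(t+j)q$. By \eqref{final}, $\|U_j\|_s\lesssim[q]_s$, uniformly in $j$ and $t$.

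For $l>j$, the boundary data of $U_j$ and $U_l$ agree after time $2-j$. Proposition \ref{prop:est}, started at that time, gives
\[
\|(U_j-U_l)(t)\|_{s-1}\lesssim e^{-\gamma(t+j)} .
\]
So $U_j$ converges in $C^1$ on compact sets to a limit $U$, which satisfies $\Xi=0$, $P=0$ and \eqref{bc2}. The limit inherits the bound $\|U\|_s\le\eps_1$, and is therefore of class $C^{s-2}$.

The proof of Proposition \ref{prop:est} with $m=s-1$ uses only the regularity in \eqref{boot}. Apply it to two solutions on $\R\times B$ that obey this bound and have the same $q$, and let the initial time tend to $-\infty$. It follows that they coincide. The problem is invariant under time translations, so periodicity follows from uniqueness.
\end{proof}

\end{document}
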